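# Berezin–Li–Yau inequalities on spheres with a remainder of optimal order, and Pólya inequalities on $\mathbb S^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We strengthen the Berezin–Li–Yau and Kröger inequalities of Strichartz and Ilyin–Laptev in two ways. First, for every open subset of $\mathbb S^d$ and every Riesz exponent $\sigma\ge1$, we add an explicit remainder of the order of the second Weyl term, bounded below in terms of the volume alone. The same follows in $\mathbb R^d$. Second, on $\mathbb S^2$ we reach $\sigma=0$: every simply connected domain satisfies Pólya's Dirichlet and Neumann inequalities at each energy $n(n+1)$. The hemisphere gives equality, and the statement fails at every other positive energy.

## 1. Introduction

Let $d\ge2$ and let $\Omega\subset\mathbb S^d$ be open and nonempty. Denote its Dirichlet eigenvalues by $\lambda_1\le\lambda_2\le\cdots$ and its Neumann eigenvalues by $0=\mu_1\le\mu_2\le\cdots$. In every statement about the $\mu_j$ we assume that $H^1(\Omega)\hookrightarrow L^2(\Omega)$ is compact.

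Let $E_1\le E_2\le\cdots$ be the eigenvalues of the whole sphere, that is, the numbers $\Lambda_n=n(n+d-1)$ repeated with multiplicity. Put
$$
a=\frac{|\Omega|}{|\mathbb S^d|},\qquad R_\sigma(\lambda)=\sum_i(\lambda-E_i)_+^\sigma,\qquad L_{\sigma,d}=\frac{\Gamma(\sigma+1)}{(4\pi)^{d/2}\Gamma(\sigma+1+d/2)} .
$$

### Known results

The main theorem of Ilyin and Laptev [IL] states that, for $\sigma\ge1$,
$$
\sum_j(\lambda-\lambda_j)_+^\sigma\le aR_\sigma(\lambda)\le\sum_j(\lambda-\mu_j)_+^\sigma. \tag{1}
$$
The corresponding bounds for eigenvalue sums go back to Strichartz [S]. It is also shown in [IL] that $R_1(\lambda)\ge L_{1,d}|\mathbb S^d|\lambda^{1+d/2}$, and that on $\mathbb S^2$
$$
\lambda_k\ge\tfrac12(W_k-1),\qquad \mu_{k+1}\le 2W_k,\qquad\text{where } W_k=4\pi k/|\Omega|. \tag{2}
$$
Buoso, Luzzini, Provenzano and Stubbe [BLPS] obtained refined bounds for spheres and hemispheres. They also proved the Euclidean Berezin bound for domains in a hemisphere of $\mathbb S^2$.

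The two-term Weyl law suggests that (1) can be improved by a relative amount of order $\lambda^{-1/2}$. The best results of this kind concern $\mathbb R^d$.

- The order $\lambda^{-1/2}$ is known in the Dirichlet case for $\sigma\ge3/2$ (Weidl [W]), and for convex domains (Frank–Larson [FL]). It is known in the Neumann case with a coefficient depending on the width of $\Omega$ (Harrell–Stubbe [HS]).
- For $\sigma=1$, Kovařík, Vugalter and Weidl [KVW] almost reached this order for planar Dirichlet problems, under assumptions on the boundary.
- For $\sigma=1$ and general sets, Melas [M] gained the order $\lambda^{-1}$ in the Dirichlet case, with a coefficient involving the moment of inertia. Frank, Larson and Pfeiffer [FLP] obtained an exponentially small gain depending only on the volume. Wang and Xie [WX] recently improved the Li–Yau bound for $\sum_{j\le k}\lambda_j$ by a factor $1+c_dk^{-2/d}$. The Weyl law predicts the order $k^{-1/d}$.

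For $\sigma=0$, Tang and Wang [TW1, TW2] recently proved Pólya's conjecture, with strict inequalities, for bounded simply connected planar domains (Lipschitz in the Neumann case). On the sphere, Pólya inequalities were known for special domains, such as the two-dimensional hemisphere and certain lunes [FMS, FS].

### New results

Let $\omega(h)$ be the probability that exactly one endpoint of a uniformly random geodesic arc of length $h$ lies in $\Omega$. Set
$$
\delta(\lambda)=\sup\{\omega(h):0\le h\le 1/(3\sqrt\lambda)\}.
$$
Let $m=\min(a,1-a)$, and let $r$ be the radius of a cap of volume $2m|\mathbb S^d|$. The volume of a cap divided by the $d$-th power of its radius is decreasing, so $r\le\pi(2m)^{1/d}$.

**Theorem A.** *For every open $\Omega\subset\mathbb S^d$, every $\sigma\ge1$ and every $\lambda>0$,*
$$
\sum_j(\lambda-\lambda_j)_+^\sigma\le\Big(a-\frac{\delta(\lambda)}{16}\Big)R_\sigma(\lambda),\qquad
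\sum_j(\lambda-\mu_j)_+^\sigma\ge\Big(a+\frac{\delta(\lambda)}{18(d+4)}\Big)R_\sigma(\lambda).
$$
*Moreover,*
$$
\delta(\lambda)\ge\frac{m}{1+3r\sqrt\lambda}. \tag{3}
$$

Thus (1) is strictly improved, with no additional hypothesis, whenever $0<a<1$. For $\lambda\ge m^{-2/d}$ the gain is at least
$$
c_{\sigma,d}\,m^{(d-1)/d}\lambda^{\sigma+(d-1)/2}.
$$
This power of $\lambda$ is optimal. Indeed, on a hemisphere the Neumann and Dirichlet multiplicities of $\Lambda_n$ differ by $\binom{n+d-2}{d-2}$, so the two outer terms of (1) differ by $O(\lambda^{\sigma+(d-1)/2})$.

Rescaling gives a volume-only remainder of optimal order in Euclidean space.

**Corollary 1.** *Let $\Omega\subset\mathbb R^d$ be open of finite measure, and bounded in the Neumann case. Let $\varrho$ be the radius of a ball of volume $2|\Omega|$, and put $\eta=(1+3\varrho\sqrt\lambda)^{-1}$. For $\sigma\ge1$ and $\lambda>0$,*
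$$
\sum_j(\lambda-\lambda_j)_+^\sigma\le\Big(1-\frac\eta{16}\Big)L_{\sigma,d}|\Omega|\lambda^{\sigma+\frac d2},\qquad
\sum_j(\lambda-\mu_j)_+^\sigma\ge\Big(1+\frac{\eta}{18(d+4)}\Big)L_{\sigma,d}|\Omega|\lambda^{\sigma+\frac d2}.
$$
*In particular, with $c_d>0$ depending only on $d$,*
$$
\sum_{j\le k}\lambda_j\ge\big(1+c_dk^{-1/d}\big)\frac d{d+2}\,(L_{0,d}|\Omega|)^{-2/d}\,k^{1+2/d}.
$$

Our second theorem concerns the counting functions.

**Theorem B.** *Let $\Lambda=n(n+1)$, where $n\ge1$ is an integer.*

*(i) If $\Omega\subset\mathbb S^2$ is connected and bounded by $b+1$ disjoint smooth Jordan curves, then*
$$
\#\{j:\lambda_j\le\Lambda\}\le\frac{|\Omega|}{4\pi}\Lambda+bn,\qquad
\#\{j:\mu_j<\Lambda\}\ge\frac{|\Omega|}{4\pi}\Lambda-b(n+1).
$$

*(ii) If $\Omega\subset\mathbb S^2$ is any simply connected domain, then*
$$
\#\{j:\lambda_j<\Lambda\}<\frac{|\Omega|}{4\pi}\Lambda\le\#\{j:\mu_j\le\Lambda\}.
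$$

For $b=0$, part (i) is sharp in two senses.

- On the hemisphere, $l(l+1)$ has Dirichlet multiplicity $l$ and Neumann multiplicity $l+1$. Hence both inequalities are equalities for every $n$.
- The pair of inequalities cannot hold for all such domains at any other energy. Suppose $\Lambda_{n-1}<\lambda<\Lambda_n$, and let $\Omega$ be the complement of a small cap. As the cap shrinks, both spectra converge to that of the sphere, so both counting functions eventually equal $n^2$ at $\lambda$. But $|\Omega|\lambda/4\pi$ varies with the cap.

Theorem B removes the factors $\frac12$ and $2$ in (2).

**Corollary 2.** *Let $\Omega\subset\mathbb S^2$ be a simply connected domain and $k\ge1$. Define the integer $n\ge0$ by $n(n+1)\le W_k<(n+1)(n+2)$. Then*
$$
\lambda_k\ge n(n+1)>W_k-2\sqrt{W_k},\qquad \mu_{k+1}\le(n+1)(n+2)\le W_k+2\sqrt{W_k}+2 .
$$

The constants in Theorem A are not claimed to be optimal. We do not know whether the terms containing $b$ in Theorem B can be removed.

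## 2. The Fourier tail of an indicator function

In Sections 2 and 3, functions on the sphere are real and the measure on $\mathbb S^d$ has total mass one. Let $\chi$ be the indicator function of $\Omega$. For $t\ge0$, let $\mathcal P_t$ be the space of polynomials of degree at most $t$ restricted to $\mathbb S^d$, and let $\Pi_t$ be the orthogonal projection onto it. Put
$$
\mathcal E(t)=\|\chi-\Pi_t\chi\|^2 .
$$
This function is nonincreasing, and $\mathcal E(0)=a(1-a)$.

The next lemma bounds $\mathcal E$ from below by using subadditivity, an idea used in Gaussian space in [KKO].

**Lemma 3.** *We have $\mathcal E(3\sqrt\lambda)\ge\delta(\lambda)/12$, and (3) holds.*

*Proof.* Let $\gamma(\theta)=x\cos\theta+\xi\sin\theta$, where $(x,\xi)$ is a uniformly random orthonormal pair in $\mathbb R^{d+1}$. For every $\theta$,
$$
\omega(h)=\mathbb E|\chi(\gamma(\theta+h))-\chi(\gamma(\theta))|=\mathbb E|\chi(\gamma(\theta+h))-\chi(\gamma(\theta))|^2 .
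$$
The first expression shows that $\omega$ is subadditive. The second gives
$$
\omega(h)=\sum_{j\in\mathbb Z}4\sin^2(jh/2)\,\alpha_j,\qquad \alpha_j=\mathbb E\,|\widehat{\chi\circ\gamma}(j)|^2 .
$$
Since $(\Pi_t\chi)\circ\gamma$ is a trigonometric polynomial of degree at most $t$, we have $\mathcal E(t)\ge\sum_{|j|>t}\alpha_j$.

Let $h\le1/t$ and $s_j=\sin(jh/2)$. Then $4s_j^2\le1$ for $|j|\le t$. Using $\omega(2h)\le2\omega(h)$, we obtain
$$
\omega(h)\le3\omega(h)-\omega(2h)=\sum_j4s_j^2(4s_j^2-1)\alpha_j\le12\sum_{|j|>t}\alpha_j\le12\,\mathcal E(t).
$$
This proves the first claim.

For (3), assume $m>0$. Let $A$ be $\Omega$ or its complement, chosen to have measure $m$. Choose $x$ uniformly on the sphere, and then $y$ uniformly in the cap of radius $r$ about $x$. This cap has measure $2m$, so $\mathbb P(x\in A,\ y\notin A)\ge m/2$.

The law of $(x,y)$ is symmetric, so $\mathbb E\,\omega(\operatorname{dist}(x,y))\ge m$. Hence $\omega(h)\ge m$ for some $h\le r$. With $N=\lceil3r\sqrt\lambda\,\rceil$, subadditivity gives $\delta(\lambda)\ge\omega(h/N)\ge m/N$. ∎

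## 3. Proof of Theorem A

Let $(Y_i)$ be an orthonormal basis of spherical harmonics, with $-\Delta Y_i=E_iY_i$. Fix $\lambda>0$ and write
$$
I=\{i:E_i<\lambda\},\qquad w_i=(\lambda-E_i)_+,\qquad R=R_1(\lambda),\qquad Q=1-\Pi_{2\sqrt\lambda}.
$$
Since $\Lambda_n\ge n^2$, we have $Y_i\in\mathcal P_{\sqrt\lambda}$ for $i\in I$, and $E_i>4\lambda$ whenever $QY_i\ne0$. By rotation invariance, the following identities hold pointwise:
$$
\sum_iw_iY_i^2=R,\qquad\sum_{i\in I}\big(|\nabla Y_i|^2-\lambda Y_i^2\big)=-R. \tag{4}
$$

As in [FL, FLP], we keep the nonnegative terms that the usual proof of (1) discards. There are two of them for each boundary condition. We show that their sum controls $\mathcal E$.

### 3.1. The Dirichlet case, $\sigma=1$

Extend by zero the Dirichlet eigenfunctions with $\lambda_j<\lambda$. They belong to $H^1(\mathbb S^d)$. Let $P$ be the orthogonal projection onto their span. Expanding them in the basis $(Y_i)$ gives
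$$
\sum_j(\lambda-\lambda_j)_+=\sum_i(\lambda-E_i)\|PY_i\|^2 .
$$
By (4), $aR=\sum_iw_i\|\chi Y_i\|^2$. Also $\|\chi Y_i\|^2=\|PY_i\|^2+\|(\chi-P)Y_i\|^2$. Therefore
$$
\mathcal D:=aR-\sum_j(\lambda-\lambda_j)_+=\sum_iw_i\|(\chi-P)Y_i\|^2+\sum_i(E_i-\lambda)_+\|PY_i\|^2 .
$$

The operators $QP$ and $PQ$ have the same Hilbert–Schmidt norm, so
$$
\sum_iw_i\|QPY_i\|^2\le\lambda\sum_i\|PQY_i\|^2\le\frac13\sum_i(E_i-\lambda)_+\|PY_i\|^2 .
$$
Since $\|Q(\chi Y_i)\|^2\le\frac43\|(\chi-P)Y_i\|^2+4\|QPY_i\|^2$, it follows that
$$
\sum_iw_i\|Q(\chi Y_i)\|^2\le\tfrac43\mathcal D. \tag{5}
$$

Now put
$$
g=R^{-1}\sum_iw_iY_i\,\Pi_{2\sqrt\lambda}(\chi Y_i)\in\mathcal P_{3\sqrt\lambda}.
$$
By (4), $\chi-g=R^{-1}\sum_iw_iY_i\,Q(\chi Y_i)$. The Cauchy–Schwarz inequality and (4) give, pointwise,
$$
|\chi-g|^2\le R^{-1}\sum_iw_i|Q(\chi Y_i)|^2 .
$$
Integrating and using (5), we conclude that
$$
\mathcal D\ge\tfrac34\,\mathcal E(3\sqrt\lambda)\,R. \tag{6}
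$$

### 3.2. The Neumann case, $\sigma=1$

Let $K=-\Delta_\Omega^N-\lambda=K_+-K_-$ on $L^2(\Omega)$. Its form is
$$
\mathfrak k(f,g)=\int_\Omega(\nabla f\cdot\nabla g-\lambda fg).
$$
Functions on the sphere are restricted to $\Omega$ when $K_\pm$ is applied, and the result is extended by zero. We have $0\le K_-\le\lambda$ and $\|K_+^{1/2}g\|\le\|\nabla g\|$.

Parseval's identity gives $\sum_j(\lambda-\mu_j)_+=\sum_i\|K_-^{1/2}Y_i\|^2$. By (4), $\sum_{i\in I}\mathfrak k(Y_i,Y_i)=-aR$. Adding these identities,
$$
\mathcal N:=\sum_j(\lambda-\mu_j)_+-aR=\mathcal N_++\mathcal N_-,
$$
where
$$
\mathcal N_+=\sum_{i\in I}\|K_+^{1/2}Y_i\|^2,\qquad \mathcal N_-=\sum_{l\notin I}\|K_-^{1/2}Y_l\|^2 .
$$

**A duality bound.** Suppose that the functions $g_i\in H^1(\mathbb S^d)$, $i\in I$, are orthogonal to every $Y_l$ with $l\in I$. Then
$$
\Big|\sum_{i\in I}\langle K_+^{1/2}Y_i,K_+^{1/2}g_i\rangle\Big|^2\le\mathcal N_+\sum_{i\in I}\|\nabla g_i\|^2 .
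$$
By Bessel's inequality,
$$
\sum_{i\in I,\ l\notin I}\langle K_-Y_i,Y_l\rangle^2\le\sum_{l\notin I}\|K_-Y_l\|^2\le\lambda\mathcal N_- .
$$
Expanding each $g_i$ in the $Y_l$ with $l\notin I$ therefore gives
$$
\Big|\sum_{i\in I}\langle K_-Y_i,g_i\rangle\Big|^2\le\lambda\mathcal N_-\sum_{i\in I}\|g_i\|^2 .
$$
Together these estimates yield
$$
\Big|\sum_{i\in I}\mathfrak k(Y_i,g_i)\Big|^2\le\mathcal N\sum_{i\in I}\big(\|\nabla g_i\|^2+\lambda\|g_i\|^2\big). \tag{7}
$$

**Choice of the $g_i$.** Let $f\in H^2(\mathbb S^d)$ be the solution of $\Delta f=Q\chi$ that is orthogonal to $\mathcal P_{2\sqrt\lambda}$. Write $\mathcal E=\mathcal E(2\sqrt\lambda)$. Bochner's formula gives $\|\nabla^2u\|\le\|\Delta u\|$ for all $u\in H^2(\mathbb S^d)$. Hence
$$
\int_\Omega\Delta f=\mathcal E,\qquad\|\nabla^2f\|^2\le\mathcal E,\qquad\|\nabla f\|^2\le\frac{\mathcal E}{4\lambda}. \tag{8}
$$

Take $g_i=\nabla f\cdot\nabla Y_i$. For $i,l\in I$,
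$$
2\operatorname{div}(Y_l\nabla Y_i)=\Delta(Y_lY_i)+(E_l-E_i)Y_lY_i\in\mathcal P_{2\sqrt\lambda}.
$$
Thus $\langle g_i,Y_l\rangle=-\langle f,\operatorname{div}(Y_l\nabla Y_i)\rangle=0$, and (7) applies.

Put $S=\sum_{i\in I}E_i$ and $T=\sum_{i\in I}\|\nabla^2Y_i\|^2$. Then $T\le\sum_{i\in I}E_i^2\le\lambda S$. The tensor fields below are $O(d+1)$-invariant, and the stabilizer of a point acts on its tangent space as $O(d)$. So those of odd order vanish, and those of order two are constant multiples of the identity:
$$
\sum_{i\in I}Y_i\nabla Y_i=0,\qquad\sum_{i\in I}\nabla Y_i\otimes\nabla^2Y_i=0,
$$
$$
\sum_{i\in I}\nabla Y_i\otimes\nabla Y_i=\frac Sd\,\mathrm{Id},\qquad\sum_{i\in I}(\nabla^2Y_i)^2=\frac Td\,\mathrm{Id}.
$$
Since $\nabla g_i=(\nabla^2f)\nabla Y_i+(\nabla^2Y_i)\nabla f$, these identities and (8) give
$$
\sum_{i\in I}\mathfrak k(Y_i,g_i)=\frac Sd\int_\Omega\Delta f=\frac Sd\,\mathcal E
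$$
and
$$
\sum_{i\in I}\big(\|\nabla g_i\|^2+\lambda\|g_i\|^2\big)=\frac Sd\|\nabla^2f\|^2+\frac{T+\lambda S}d\|\nabla f\|^2\le\frac{3S}{2d}\,\mathcal E .
$$
By (7), $\mathcal N\ge\frac{2S}{3d}\mathcal E$.

**Comparison of $S$ and $R$.** Let $\Lambda_n<\lambda\le\Lambda_{n+1}$. The summation formulas in the appendix of [IL] say that $S=\frac d{d+2}\,n(n+d)\,|I|$. Hence
$$
R\le\Lambda_{n+1}|I|-S=\frac{(n+d)(2n+d+2)}{d+2}\,|I| .
$$
If $n\ge1$, this gives $\frac S{dR}\ge\frac n{2n+d+2}\ge\frac1{d+4}$. If $n=0$, then $R=\lambda$, and $\mu_1=0$ gives directly $\mathcal N\ge(1-a)R\ge\mathcal ER$. In both cases,
$$
\mathcal N\ge\frac2{3(d+4)}\,\mathcal E(3\sqrt\lambda)\,R. \tag{9}
$$

### 3.3. Conclusion

Lemma 3, (6) and (9) prove Theorem A for $\sigma=1$. Since $\delta$ is nonincreasing, these inequalities hold at every $\tau\in(0,\lambda]$ with $\delta(\lambda)$ in place of $\delta(\tau)$. For $\sigma>1$, integrate them using the Aizenman–Lieb identity
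$$
(\lambda-E)_+^\sigma=\sigma(\sigma-1)\int_0^\lambda(\lambda-\tau)^{\sigma-2}(\tau-E)_+\,d\tau\qquad(E\ge0).
$$
This completes the proof. ∎

*Proof of Corollary 1.* First let $\Omega$ be bounded. Identify $\mathbb R^d$ with a tangent space of $\mathbb S^d$, and put $\Omega_\varepsilon=\exp(\varepsilon\Omega)$. The metric pulled back to $\Omega$ is $\varepsilon^2(\mathrm{Id}+O(\varepsilon^2))$. By the min–max principle, the eigenvalues of $\Omega_\varepsilon$ are those of $\Omega$ multiplied by $\varepsilon^{-2}(1+O(\varepsilon^2))$, uniformly in the index.

For small $\varepsilon$ we have $m=a$, $|\Omega_\varepsilon|\sim\varepsilon^d|\Omega|$ and $r\sim\varepsilon\varrho$. Apply Theorem A at the energy $\lambda/\varepsilon^2$. Let $\varepsilon\to0$, using Weyl's law $R_\sigma(\tau)\sim L_{\sigma,d}|\mathbb S^d|\tau^{\sigma+d/2}$. This gives both Riesz mean bounds. For unbounded $\Omega$, the Dirichlet bound follows by exhaustion with bounded open subsets.

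Finally, use $\sum_{j\le k}\lambda_j\ge k\lambda-\sum_j(\lambda-\lambda_j)_+$ with $\lambda=(k/(L_{0,d}|\Omega|))^{2/d}$. The right side is at least $\frac d{d+2}k\lambda\,(1+\frac\eta{8d})$, and $\varrho\sqrt\lambda$ equals $k^{1/d}$ times a constant depending only on $d$. ∎

## 4. Proof of Theorem B

Tang and Wang [TW1] introduced the following mechanism in the plane. They transport the sequence $\partial u,\partial^2u,\dots$ along the boundary by a unitary connection on $\ell^2$. The curvature has rank one, and its trace gives the area.

On the sphere, the analogous recursion has coefficients $\sqrt{\lambda-s(s+1)}$. In general these become imaginary, and unitarity is lost. For $\lambda=n(n+1)$, however, they define a unitary connection of finite rank. We combine this connection with a Bochner–Kodaira identity and an index count under boundary conditions of Atiyah–Patodi–Singer type. This replaces the eigenphase analysis of [TW1] and also applies to domains with holes.

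Until §4.5, $\Omega$ is as in part (i). By stereographic projection from an exterior point, we regard it as a bounded smooth domain in $\mathbb C$. Functions are now complex-valued. Integrals and norms over $\Omega$ use Lebesgue measure, and inner products are linear in the first argument. Write $\partial=\partial/\partial z$, $\bar\partial=\partial/\partial\bar z$, and
$$
\varphi=\log(1+|z|^2),\qquad\rho=e^{-2\varphi}=\partial\bar\partial\varphi .
$$
The spherical metric is $4\rho|dz|^2$, so $\int_\Omega\rho=\pi a$. By conformal invariance of the Dirichlet integral, the quadratic form of $-\Delta-\Lambda$ is $4q$, where
$$
q(u)=\tfrac12\|\partial u\|^2+\tfrac12\|\bar\partial u\|^2-\Lambda\int_\Omega\rho|u|^2 .
$$

Let $\Gamma_0,\dots,\Gamma_b$ be the boundary curves, with $\Gamma_0$ the outer one. Let $U_l$ be the component of $\widehat{\mathbb C}\setminus\Gamma_l$ containing $\Omega$, and let $F_l:\mathbb D\to U_l$ be a Riemann map. By the Kellogg–Warschawski theorem, $\gamma_l(t)=F_l(e^{it})$ is a smooth regular parametrization of $\Gamma_l$ by $\mathbb T=\mathbb R/2\pi\mathbb Z$. It is positively oriented with respect to $\Omega$.

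### 4.1. Two lemmas

Let $P_+$ be the projection onto the Fourier modes $e^{ijt}$ with $j\ge0$, and put $H_+=P_+H^{1/2}(\mathbb T;\mathbb C^p)$. We use the classical index theorem for Toeplitz operators [GK]:

> If $A:\mathbb T\to GL_p(\mathbb C)$ is smooth, then $P_+A$ is Fredholm on $H_+$, with index $-\operatorname{wind}\det A$.

The commutator $[P_+,A]$ is smoothing, so the index does not depend on the Sobolev exponent.

**Lemma 4.** *Let $B$ be a smooth $p\times p$ matrix function on $\overline\Omega$, and let $G_l:\mathbb T\to GL_p(\mathbb C)$ be smooth. The operator*
$$
\mathcal T:H^1(\Omega;\mathbb C^p)\to L^2(\Omega;\mathbb C^p)\oplus (H_+)^{b+1},\qquad
\mathcal Tv=\Big(\bar\partial v+Bv,\ \big(P_+G_l^{-1}(v\circ\gamma_l)\big)_{l=0}^b\Big),
$$
*is Fredholm, with index $\sum_l\operatorname{wind}\det G_l-bp$.*

*Proof.* The term $Bv$ is a compact perturbation, so assume $B=0$.

First let every $G_l$ be the identity. The Cauchy transform is a bounded right inverse of $\bar\partial:H^1\to L^2$. It therefore suffices to compute the index of the boundary map on the space $\mathcal O$ of holomorphic $H^1$ functions.

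By Cauchy's formula, each $v\in\mathcal O$ is uniquely a sum $f_0+\dots+f_b$, where $f_l$ is holomorphic in $U_l$ and $f_l(\infty)=0$ for $l\ge1$. Each $f_l$ is smooth near the other boundary curves. So $v\in H^1$ exactly when every $f_l\circ F_l$ has finite Dirichlet integral, that is, has boundary values in $H_+$.

Thus $v\mapsto(f_l\circ\gamma_l)_l$ is an isomorphism of $\mathcal O$ onto a closed subspace of $(H_+)^{b+1}$ of codimension $bp$. The boundary map differs from it by the compact terms $P_+(f_k\circ\gamma_l)$, $k\ne l$. Its index is therefore $-bp$.

For general $G_l$, the operators $P_+G_l^{-1}(1-P_+)$ are compact. Up to a compact operator, $\mathcal T$ is then the operator just considered, followed by the Toeplitz operators $P_+G_l^{-1}$ on the boundary components. The indices add. ∎

**Lemma 5.** *Let $H$ be a smooth Hermitian $p\times p$ matrix function on $\mathbb T$, and let $\mathcal J$ be $[0,1)$ or $(-1,0]$. There exist a smooth unitary matrix function $G$ on $\mathbb T$ and a constant Hermitian matrix $\Theta$ with spectrum in $\mathcal J$ such that*
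$$
\operatorname{wind}\det G=\frac1{2\pi}\int_{\mathbb T}\operatorname{tr}H\,dt+\operatorname{tr}\Theta \tag{10}
$$
*and, for every $y=G\sum_je^{ijt}y_j\in H^{1/2}(\mathbb T;\mathbb C^p)$,*
$$
\int_{\mathbb T}\langle iy'+Hy,y\rangle\,dt=-2\pi\sum_j\langle(j+\Theta)y_j,y_j\rangle . \tag{11}
$$

Here and below, integrals containing $y'$ are understood as $H^{-1/2}$–$H^{1/2}$ pairings.

*Proof.* Solve $V'=iHV$ with $V(0)=\mathrm{Id}$. Then $V$ is unitary, and $V(2\pi)=e^{-2\pi i\Theta}$ for a Hermitian $\Theta$ with spectrum in $\mathcal J$. The function $G(t)=V(t)e^{it\Theta}$ is $2\pi$-periodic and satisfies $iG'+HG=-G\Theta$. This gives (11). Formula (10) follows from $(\det G)'=i(\operatorname{tr}H+\operatorname{tr}\Theta)\det G$. ∎

### 4.2. A connection with curvature of rank one

Let $\kappa=1$ in the Dirichlet case and $\kappa=0$ in the Neumann case. We use vectors $v=(v_\kappa,\dots,v_n)$, with standard basis $\mathbf e_\kappa,\dots,\mathbf e_n$ and the convention $v_{n+1}=0$. Put $c_s=\sqrt{\Lambda-s(s+1)}$, so that $c_s>0$ for $s<n$ and $c_n=0$. Define
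$$
(Jv)_s=sv_s,\qquad(Cv)_s=c_sv_{s+1},\qquad M=(\partial\varphi)J-e^{-\varphi}C,
$$
$$
X=\partial+M,\qquad Z=\bar\partial-M^* .
$$
In components,
$$
(Xv)_s=e^{-s\varphi}\partial(e^{s\varphi}v_s)-c_se^{-\varphi}v_{s+1}. \tag{12}
$$
An antiholomorphic function in $H_0^1(\Omega)$ is zero. So downward induction on $s$ in (12) shows that
$$
Xv=0\ \text{ and }\ v|_{\partial\Omega}=0\quad\Longrightarrow\quad v=0. \tag{13}
$$

We now compute the commutator $[Z,X]=\bar\partial M+\partial M^*+[M,M^*]$. Using $[J,C]=-C$ and $[J,C^*]=C^*$, we find
$$
\bar\partial M+\partial M^*=2\rho J+e^{-\varphi}\big((\bar\partial\varphi)C+(\partial\varphi)C^*\big),
$$
$$
[M,M^*]=\rho[C,C^*]-e^{-\varphi}\big((\bar\partial\varphi)C+(\partial\varphi)C^*\big).
$$
The matrix $2J+[C,C^*]$ is diagonal. For $s>\kappa$ its entry is $2s+c_s^2-c_{s-1}^2=0$. For $s=\kappa$ it is $2\kappa+c_\kappa^2=\Lambda$. Therefore
$$
[Z,X]v=\Lambda\rho\,v_\kappa\mathbf e_\kappa. \tag{14}
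$$

For smooth vector functions $f,g$,
$$
\partial\langle f,g\rangle=\langle Xf,g\rangle+\langle f,Zg\rangle,\qquad
\bar\partial\langle f,g\rangle=\langle Zf,g\rangle+\langle f,Xg\rangle. \tag{15}
$$
Together with (14), this gives
$$
|Zv|^2-|Xv|^2=\Lambda\rho|v_\kappa|^2+\partial\langle Zv,v\rangle-\bar\partial\langle Xv,v\rangle .
$$
Integrate, using $\oint f\,dz=2i\int_\Omega\bar\partial f$ and $\oint f\,d\bar z=-2i\int_\Omega\partial f$. We obtain
$$
\|Zv\|^2=\|Xv\|^2+\Lambda\int_\Omega\rho|v_\kappa|^2+\mathcal B(v), \tag{16}
$$
where
$$
\mathcal B(v)=\frac12\sum_l\int_{\mathbb T}\langle iv'+H_lv,v\rangle\,dt,\qquad H_l=i\big(\gamma_l'M-\overline{\gamma_l'}M^*\big).
$$
In the $l$-th integral, $v$ and $M$ are evaluated along $\gamma_l$, and the prime denotes $d/dt$. By density, (16) holds for all $v\in H^1$.

The matrices $H_l$ are Hermitian. Since $\operatorname{tr}J=\Lambda/2$ and $\operatorname{tr}C=0$,
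$$
\frac1{2\pi}\sum_l\int_{\mathbb T}\operatorname{tr}H_l\,dt=\frac{i\Lambda}{4\pi}\oint_{\partial\Omega}(\partial\varphi\,dz-\bar\partial\varphi\,d\bar z)=-\frac\Lambda\pi\int_\Omega\rho=-a\Lambda. \tag{17}
$$

### 4.3. The Dirichlet inequality in (i)

Take $\kappa=1$, so that $p=n$. Apply Lemma 5 to each $H_l$ with $\mathcal J=[0,1)$, obtaining $G_l$ and $\Theta_l$. Let $\mathcal T$ be the operator of Lemma 4 with these $G_l$ and with $B=-M^*$. Since $\operatorname{tr}\Theta_l\ge0$, formulas (10) and (17) give
$$
\operatorname{ind}\mathcal T\ge-a\Lambda-bn .
$$

Let $\mathcal W\subset H_0^1(\Omega)$ be the span of the Dirichlet eigenfunctions with $\lambda_j\le\Lambda$. Then $q\le0$ on $\mathcal W$. Put $\beta=\sqrt\Lambda\,e^{-\varphi}\mathbf e_1$. The operator
$$
(v,u)\mapsto\mathcal Tv-(u\beta,0),\qquad(v,u)\in H^1(\Omega;\mathbb C^n)\oplus\mathcal W,
$$
has index $\operatorname{ind}\mathcal T+\dim\mathcal W$. We show that it is injective. Its index is then at most zero, which gives the required bound $\dim\mathcal W\le a\Lambda+bn$.

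Let $(v,u)$ lie in the kernel. Then $Zv=u\beta$, and each $G_l^{-1}(v\circ\gamma_l)$ contains only Fourier modes $j\le-1$. For these modes, $j+\Theta_l$ is negative definite. By (11), $\mathcal B(v)\ge0$, with equality only if $v|_{\partial\Omega}=0$.

Put $w=\sqrt\Lambda\,e^{-\varphi}v_1$. By (12), $X(u\beta)=(\partial u)\beta$. Since $u\in H_0^1$, integrating the first identity in (15) gives
$$
\int_\Omega(\partial u)\,\bar w=-\int_\Omega\langle u\beta,Zv\rangle=-\|Zv\|^2 .
$$
Also $\|\partial u\|=\|\bar\partial u\|$, so $q(u)=\|\partial u\|^2-\|Zv\|^2$. Consequently
$$
\|\partial u+w\|^2=q(u)-\|Zv\|^2+\|w\|^2 .
$$
By (16), this is the identity
$$
q(u)=\|\partial u+w\|^2+\|Xv\|^2+\mathcal B(v).
$$
The left side is nonpositive, and each term on the right is nonnegative. Hence $Xv=0$ and $v|_{\partial\Omega}=0$. By (13), $v=0$, and then $u=0$. ∎

### 4.4. The Neumann inequality in (i)

Take $\kappa=0$, so that $p=n+1$. Let
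$$
D=\operatorname{diag}(2^{-1/2},1,\dots,1),\qquad\widetilde H_l=D^{-1}H_lD^{-1}.
$$
The $(0,0)$ entry of $H_l$ is zero, so $\operatorname{tr}\widetilde H_l=\operatorname{tr}H_l$. Apply Lemma 5 to each $\widetilde H_l$ with $\mathcal J=(-1,0]$, obtaining $G_l$ and $\Theta_l$.

Let $\mathcal V$ be the space of all $v\in H^1(\Omega;\mathbb C^{n+1})$ such that $Xv=0$ and each $G_l^{-1}D(v\circ\gamma_l)$ contains only Fourier modes $j\ge1$. Complex conjugation maps $\mathcal V$ onto the kernel of the operator in Lemma 4 with $B=\overline M$ and with boundary matrices $D^{-1}\overline{G_l}$. Since $\operatorname{tr}\Theta_l\le0$, formulas (10) and (17) give
$$
\dim\mathcal V\ge-\sum_l\operatorname{wind}\det G_l-b(n+1)\ge a\Lambda-b(n+1). \tag{18}
$$

Let $0\ne v\in\mathcal V$ and put $u=v_0$. We have $(Zv)_0=\bar\partial u$, so (16) yields
$$
\|\bar\partial u\|^2-\Lambda\int_\Omega\rho|u|^2\le\mathcal B(v).
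$$
The integration by parts leading to (16), applied to a scalar function with $M=0$, gives
$$
\|\bar\partial u\|^2-\|\partial u\|^2=\frac12\sum_l\int_{\mathbb T}iu'\bar u\,dt .
$$
Combining these two relations and writing $y=Dv$, we obtain
$$
q(u)\le\mathcal B(v)-\frac14\sum_l\int_{\mathbb T}iu'\bar u\,dt=\frac12\sum_l\int_{\mathbb T}\langle iy'+\widetilde H_ly,y\rangle\,dt .
$$

By (13), $y$ does not vanish identically on $\partial\Omega$. For $j\ge1$, the matrix $j+\Theta_l$ is positive definite. So the right side is strictly negative by (11).

Thus $v\mapsto v_0$ maps $\mathcal V$ injectively onto a subspace of $H^1(\Omega)$ on which $q$ is negative definite. The min–max principle and (18) give $\#\{j:\mu_j<\Lambda\}\ge a\Lambda-b(n+1)$. ∎

### 4.5. Proof of (ii)

If the complement of $\Omega$ has at most one point, both spectra are that of the sphere. The assertion is then $n^2<n(n+1)\le(n+1)^2$.

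Otherwise, let $F:\mathbb D\to\Omega$ be a Riemann map. For $0<t<1$ put $\Omega_t=F(t\mathbb D)$ and $a_t=|\Omega_t|/4\pi$. Part (i) applies to $\Omega_t$ with $b=0$. Moreover $a_t<a$, and $a_t\to a$ as $t\to1$. In this subsection, norms refer to the spherical metric.

**Dirichlet case.** We have $\lambda_j(\Omega_t)\to\lambda_j(\Omega)$ for each $j$. Hence, for $t$ close to $1$,
$$
\#\{j:\lambda_j(\Omega)<\Lambda\}\le\#\{j:\lambda_j(\Omega_t)\le\Lambda\}\le a_t\Lambda<a\Lambda .
$$

**Neumann case.** Put $k=\lceil a\Lambda\rceil$. For $t$ close to $1$ we also have $\lceil a_t\Lambda\rceil=k$. So $\Omega_t$ has $k$ orthonormal Neumann eigenfunctions $u_1^t,\dots,u_k^t$ with eigenvalues below $\Lambda$.

Extend them to $\Omega$ by the reflection $\zeta\mapsto t^2/\bar\zeta$ in the disc coordinate. Each extension is a bounded function. By conformal invariance, its Dirichlet integral is at most $2\Lambda$. Since $\Omega$ is connected and $H^1(\Omega)\hookrightarrow L^2(\Omega)$ is compact, we have the Poincaré inequality
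$$
\|u\|_{L^2(\Omega)}\le C_\Omega\big(\|\nabla u\|_{L^2(\Omega)}+\|u\|_{L^2(\Omega_{1/2})}\big).
$$
The extensions are therefore bounded in $H^1(\Omega)$ as $t\to1$.

Along a subsequence they converge, weakly in $H^1(\Omega)$ and strongly in $L^2(\Omega)$, to functions $u_1,\dots,u_k$. These are orthonormal, because $\mathbf 1_{\Omega_t}u_j^t\to u_j$ in $L^2(\Omega)$. For each fixed $s<1$, weak lower semicontinuity gives
$$
\int_{\Omega_s}\Big|\nabla\sum_j\alpha_ju_j\Big|^2\le\Lambda\sum_j|\alpha_j|^2\qquad(\alpha\in\mathbb C^k).
$$
Letting $s\to1$ shows that $\mu_k(\Omega)\le\Lambda$. ∎

*Proof of Corollary 2.* We have $W_k=k/a$, so $a\Lambda_n\le k<a\Lambda_{n+1}$. By Theorem B(ii), fewer than $k$ Dirichlet eigenvalues lie below $\Lambda_n$; for $n=0$ this is trivial. Likewise, more than $k$ Neumann eigenvalues are at most $\Lambda_{n+1}$. Hence $\lambda_k\ge\Lambda_n$ and $\mu_{k+1}\le\Lambda_{n+1}$.

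The function $x-2\sqrt x$ increases for $x\ge1$, and $W_k\ge1$. So
$$
W_k-2\sqrt{W_k}<\Lambda_{n+1}-2(n+1)=\Lambda_n .
$$
Finally, $\Lambda_{n+1}=\Lambda_n+2n+2\le W_k+2\sqrt{W_k}+2$. ∎

**Remark.** Rescaling Corollary 2 as in the proof of Corollary 1 gives $\mu_{k+1}\le4\pi k/|\Omega|\le\lambda_k$ for bounded simply connected planar domains. This recovers the non-strict form of the theorems of Tang and Wang. In the Neumann case it requires only compactness of $H^1(\Omega)\hookrightarrow L^2(\Omega)$.
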